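\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{mthm}{Theorem}
\newtheorem{mrem}{Remark}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\begin{document}

\title{The Critical Exponent in the Liouville Theorem for Polyharmonic and Integral Gradient Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the PDE systems
$$(-\Delta)^k u_i=f_i(u_1,\dots,u_m),\quad x\in\R^n,\ i=1,\dots,m,$$
and the corresponding integral systems of any real order $0<\alpha<n$, where $f$ is a nonnegative gradient, homogeneous of degree $p$, with a positive potential. No monotonicity is assumed. We prove that, below the Sobolev exponent $\frac{n+\alpha}{n-\alpha}$, the Liouville theorem holds for all such systems if and only if
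$$p\le p_*:=\min_{j\in\Z,\ 0\le j<n-\alpha}\ \max\Big\{\frac{n+\alpha-2j}{n-\alpha},\ \frac{n-j}{n-\alpha-j}\Big\}.$$
This number is smaller than the Sobolev exponent exactly when $n>\alpha+2$. In particular, the range $p<\frac{n-1}{n-3}$ obtained by Quittner and Souplet for second order gradient systems in dimensions $n\ge5$ can be enlarged by its endpoint and no further.

Nonexistence follows from an entropy inequality for the stress tensor of a solution. Above $p_*$ we construct periodic solutions. As an application, we obtain the exact range of universal estimates for the PDE systems.
\end{abstract}

\section{Introduction}

A basic achievement of the method of moving planes, and of its integral form, is the Liouville theorem for the equation $(-\Delta)^{\alpha/2}u=u^p$ in $\R^n$: there is no positive solution when
$$1<p<p_S:=\frac{n+\alpha}{n-\alpha},$$
while at $p=p_S$ solutions exist and are classified \cite{GS,Lin,WX,CLO,CLO1}.

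In order to carry results of this kind over to systems, Chen and Li \cite{CL} studied
\begin{equation}\label{PDE}
(-\Delta)^k u_i=f_i(u),\quad x\in\R^n,\ i=1,\dots,m,
\end{equation}
where $u=(u_1,\dots,u_m)$, each $f_i$ is nonnegative, and $\sum f_i$ is superlinear. They proved that positive solutions are super polyharmonic. They deduced that, for $\alpha=2k<n$, system (\ref{PDE}) is equivalent to
\begin{equation}\label{INT}
u_i(x)=\int_{\R^n}\frac{f_i(u(y))}{|x-y|^{n-\alpha}}\,dy,\quad x\in\R^n,\ i=1,\dots,m.
\end{equation}
Liouville theorems for such systems are known in several situations, including
\smallskip

(i) exponents up to $\frac n{n-\alpha}$, where an inequality suffices \cite{CDM};

(ii) cooperative second order systems, to which moving planes apply \cite{RZ};

(iii) the Lane--Emden system, treated for $n\le4$ by Souplet \cite{S}, and recently in the whole subcritical range by OpenAI \cite{OA}, with fractional and polyharmonic versions by Mei and Wei \cite{MW} and Le \cite{Le} (see also \cite{HLZ});

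(iv) second order gradient systems that need not be cooperative, such as coupled Schr\"odinger systems \cite{DWW,TTVW,QS}.
\smallskip

In case (iv), the best result known to us is that of Quittner and Souplet \cite{QS}. They reach $p<p_S$ for $n\le4$, but only $p<\frac{n-1}{n-3}$ for $n\ge5$. The same elliptic Liouville property underlies Quittner's theorem for parabolic systems \cite{Q}. The restriction $n\le4$ has now been removed in (iii). Can it be removed for gradient systems? And what is the correct exponent for systems of higher order? We answer both questions.

Let $\R^m_+=[0,\infty)^m$ and $p>1$. We use the following conditions.
\begin{itemize}
\item[(F1)] $f=\nabla F$, where $F\in C^1(\R^m_+)$ is homogeneous of degree $p+1$. If $\alpha\le1$, we also ask that $f$ be locally Lipschitz.
\item[(F2)] There is $\xi\in(0,\infty)^m$ such that $F(u)>0$ and $\xi\cdot f(u)>0$ for all $u\in\R^m_+\setminus\{0\}$.
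\item[(F3)] $f_i\ge0$ for $i=1,\dots,m$.
\end{itemize}
Under (F1)--(F3), the system belongs to the class considered in \cite{CL}. Define
\begin{equation}\label{pstar}
p_*=\min_{j\in\Z,\ 0\le j<n-\alpha}\ \max\Big\{\frac{n+\alpha-2j}{n-\alpha},\ \frac{n-j}{n-\alpha-j}\Big\}.
\end{equation}
Our main result is

\begin{mthm}\label{T1}
Let $0<\alpha<n$ and $1<p<p_S$.

(i) If $p\le p_*$, then for every $m$ and every $F$ satisfying (F1)--(F3), the only nonnegative solution of (\ref{INT}) is $u\equiv0$.

(ii) If $p>p_*$, then there are $m$ and $q>p+1$ such that (\ref{INT}), with
\begin{equation}\label{Fq}
F(u)=\frac1{p+1}\,(u_1^q+\dots+u_m^q)^{(p+1)/q},
\end{equation}
has a smooth bounded positive solution. This $F$ satisfies (F1)--(F3).

When $\alpha=2k$, both statements hold for (\ref{PDE}).
\end{mthm}

No condition at infinity is imposed in (i).

\begin{mrem}\rm
The term $j=0$ in (\ref{pstar}) equals $p_S$, and $p_*<p_S$ if and only if $n>\alpha+2$. For $\alpha\le2$ and $n>\alpha+2$, one has $p_*=\frac{n-1}{n-1-\alpha}$. For higher orders, different terms take over in different dimensions. For the bilaplacian,
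$$p_*=\frac{n+4}{n-4}\ \ (n=5,6),\qquad p_*=\frac{n+2}{n-4}\ \ (7\le n\le10),\qquad p_*=\frac{n-2}{n-6}\ \ (n\ge10).$$
\end{mrem}

The same proof allows the $f_i$ to change sign, in a range that may be smaller.

\begin{mthm}\label{T2}
Let $0<\alpha<n$, $1<p<p_S$ and $(n-1-\alpha)p\le n-1$. Under (F1) and (F2), the only nonnegative solution of (\ref{INT}), or of (\ref{PDE}) when $\alpha=2k$, is $u\equiv0$.
\end{mthm}

For $\alpha=2$ and $n\ge5$, this gives the range of \cite{QS} together with its endpoint. By Theorem \ref{T1}(ii), the Liouville theorem is false for every $p$ with $\frac{n-1}{n-3}<p<\frac{n+2}{n-2}$. So the analogue of the Lane--Emden conjecture fails for gradient systems in every dimension $n\ge5$.

As an application, we prove

\begin{mthm}\label{T3}
Let $\alpha=2k<n$ and $1<p<p_S$. Under the hypotheses of Theorem \ref{T1}(i) or Theorem \ref{T2}, every nonnegative solution of $(-\Delta)^ku=f(u)$ in a domain $\Omega\ne\R^n$ satisfies
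\begin{equation}\label{univ}
|u(x)|\le C\,\mathrm{dist}(x,\partial\Omega)^{-\frac{2k}{p-1}},
\end{equation}
with $C$ independent of $u$ and $\Omega$. For $p>p_*$, no such estimate holds in the unit ball for the system of Theorem \ref{T1}(ii).
\end{mthm}

\begin{mrem}\rm
The number of equations in Theorem \ref{T1}(ii) is large and depends on $n$, $\alpha$ and $p$. We do not determine the critical exponent for a fixed $m$, or for the particular Schr\"odinger nonlinearities of \cite{QS}. Theorem \ref{T2} is shown to be sharp only for $\alpha\le2$.
\end{mrem}

To explain (\ref{pstar}), set
\begin{equation}\label{exps}
\lambda=n-\alpha,\qquad \theta=\frac{\alpha}{p-1},\qquad d=n-p\theta,\qquad \gamma=n-\frac{\lambda(p+1)}2 .
\end{equation}
Then $d-\lambda=-\theta$ and $(p+1)\theta=n+\theta-d$. The three conditions $p<p_S$, $\gamma>0$ and $\theta>d$ are equivalent. When they hold,
\begin{equation}\label{integer}
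p>p_*\quad\Longleftrightarrow\quad\text{there is an integer $j$ with }\gamma<j<d .
\end{equation}
The bound $\int_{B_R}|u|^p\le CR^d$ says that, seen from far away, a solution lives on a set of dimension at most $d$. On the other hand, its stress tensor is divergence free. Per unit of energy, this tensor has trace $\gamma$, and its eigenvalues are less than $1$. Its rank therefore exceeds $\gamma$, and the energy has to spread in more than $\gamma$ directions. The rank is an integer, which accounts for (\ref{integer}).

Some ingredients come from earlier work. Virial identities for Riesz potentials are used in \cite{OA}, and the stress of a pair interaction goes back to Irving and Kirkwood \cite{IK}. The principle that the rank of a divergence free matrix measure bounds its dimension from below is known in geometric measure theory; see \cite{AS,ADHR}. We need a quantitative version with a bounded error, and we prove one by the heat flow. The existence proof imposes a constraint and then shows that it is inactive, in the spirit of \cite{dPF}. It also uses radial symmetry as in \cite{St}.

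Section 2 contains the basic estimates and the passage from (\ref{PDE}) to (\ref{INT}). Section 3 is devoted to the entropy inequality. We prove Theorem \ref{T1}(i) and Theorem \ref{T2} in Section 4, Theorem \ref{T1}(ii) in Section 5, and Theorem \ref{T3} in Section 6.

A solution is always a continuous map into $\R^m_+$. We understand (\ref{PDE}) in the sense of distributions, and the integrals in (\ref{INT}) must converge absolutely. We write $Ig=|x|^{-\lambda}*g$.

\section{Basic Estimates for PDE and Integral Systems}

Assume (F1) and (F2), and put $w=\xi\cdot u$. By homogeneity,
\begin{equation}\label{comp}
|u|\le Cw,\qquad cw^p\le\xi\cdot f(u)\le C|f(u)|\le Cw^p,\qquad cw^{p+1}\le F(u)\le Cw^{p+1}.
\end{equation}
Thus a solution of (\ref{INT}) satisfies $cI(w^p)\le w\le CI(w^p)$. In Sections 2 and 4, the positive constants $c$ and $C$ depend only on $n,\alpha,p,F,\xi$. Both systems are invariant under $u\mapsto R^\theta u(x_0+Rx)$.

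\begin{lem}\label{Lmass}
Every solution of (\ref{INT}) or (\ref{PDE}) satisfies, for all $x\in\R^n$ and $R>0$,
\begin{equation}\label{mass}
\int_{B_R(x)}w^p\le CR^d,\qquad \int_{|y-x|>R}\frac{w^p(y)}{|x-y|^\lambda}\,dy\le CR^{-\theta}.
\end{equation}
If $\alpha=2k$, the solutions of (\ref{PDE}) and (\ref{INT}) are the same up to a fixed positive factor.
\end{lem}

{\bf Proof.} Let $\mu=\int_{B_R(x)}w^p$. For (\ref{INT}), we have $w\ge cR^{-\lambda}\mu$ on $B_R(x)$. Hence $\mu\ge cR^{n-\lambda p}\mu^p$, which is the first bound. For (\ref{PDE}), test the equation for $w$ with a high power $\varphi$ of a cutoff function of $B_R(x)$. H\"older's inequality gives
$$c\int w^p\varphi\le\int w\,(-\Delta)^k\varphi\le CR^{-2k+n(p-1)/p}\Big(\int w^p\varphi\Big)^{1/p},$$
and the first bound follows again. Summing over dyadic annuli yields the second.

Under (F3), the equivalence is due to Chen and Li \cite{CL}. In general we argue as in \cite{CDM}. By (\ref{mass}), the averages of $w$ and $I(w^p)$ over $B_R(x)$ are $O(R^{-\theta})$. Let $c_0|x|^{-\lambda}$ be the fundamental solution of $(-\Delta)^k$. If $u$ solves (\ref{PDE}), then $u_i-c_0I(f_i(u))$ is polyharmonic, and the averages of its absolute value over $B_R(x)$ tend to zero. By the interior estimate for polyharmonic functions, it vanishes. The converse is immediate, and $c_0$ is removed by multiplying $u$ by a constant. \hfill$\Box$
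\medskip

From now on we work with (\ref{INT}). Suppose that $w\le2^\theta\varrho^{-\theta}$ in $B_\varrho(x_0)$. Splitting the integral at $\partial B_\varrho(x_0)$ and using (\ref{mass}), we obtain
\begin{equation}\label{holder}
|u(x)-u(x_0)|\le C\varrho^{-\theta}\Big(\frac{|x-x_0|}{\varrho}\Big)^{\min\{\alpha,1\}/2},\quad x\in B_{\varrho/2}(x_0).
\end{equation}
Solutions are of class $C^1$. For $\alpha>1$, this holds because the gradient of the kernel is locally integrable. For $\alpha\le1$, it follows by iterating the H\"older estimates for Riesz potentials, since $f$ is locally Lipschitz.

\begin{lem}\label{Lbdd}
If (\ref{INT}) has a nonzero solution, then it has a bounded nonzero solution.
\end{lem}

{\bf Proof.} This is the doubling argument of \cite{PQS}. Suppose that $w(x_j)\to\infty$. Let $x_j'$ maximize $(1-|y-x_j|)^\theta w(y)$ over $\overline{B_1(x_j)}$, and put $\varrho_j=w(x_j')^{-1/\theta}$. The solutions $u^j=\varrho_j^\theta u(x_j'+\varrho_j\,\cdot)$ satisfy $w^j(0)=1$, and $w^j\le2^\theta$ on balls centered at $0$ whose radii tend to infinity. By (\ref{holder}), a subsequence converges locally uniformly. The second bound in (\ref{mass}) allows us to pass to the limit in (\ref{INT}). \hfill$\Box$
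\medskip

For $x\ne y$, write
$$\omega=\frac{x-y}{|x-y|},\qquad J(x,y)=\frac\lambda2\,\frac{f(u(x))\cdot f(u(y))}{|x-y|^\lambda},\qquad T_0(x)=\int_{\R^n}J(x,y)\,\omega\otimes\omega\,dy .$$
By (\ref{INT}) and Euler's identity,
\begin{equation}\label{trace}
\tr T_0=\frac\lambda2\,u\cdot f(u)=(n-\gamma)F(u).
\end{equation}
Under (F3), $J\ge0$, and so $T_0$ is positive semidefinite.

\begin{lem}\label{Lvir}
For every vector field $\Phi\in C_c^1(\R^n;\R^n)$,
\begin{equation}\label{vir}
\int F(u)\dv\Phi\,dx=\iint J(x,y)\,\frac{(\Phi(x)-\Phi(y))\cdot\omega}{|x-y|}\,dx\,dy .
\end{equation}
\end{lem}

{\bf Proof.} Let $G_\varepsilon$ be a radial mollification of $|x|^{-\lambda}$. Then $|\nabla G_\varepsilon(x)|\le C|x|^{-\lambda-1}$, and $G_\varepsilon*f(u)\to u$ in $C^1_{loc}$. Since $\nabla G_\varepsilon$ is odd, the left side of (\ref{vir}) equals
$$-\sum_i\int f_i(u)\,\Phi\cdot\nabla u_i=-\frac12\lim_{\varepsilon\to0}\iint f(u(x))\cdot f(u(y))\,(\Phi(x)-\Phi(y))\cdot\nabla G_\varepsilon(x-y)\,dx\,dy .$$
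The integrand is bounded by a constant times $|x-y|^{-\lambda}w^p(x)w^p(y)$. It vanishes unless $x$ or $y$ lies in the support of $\Phi$. Dominated convergence gives (\ref{vir}). \hfill$\Box$
\medskip

The next lemma finds, near each point where $w$ is large, a ball on which $u$ is almost constant. Put
$$v=1+w,\qquad \rho=v^{-1/\theta}\le1 .$$

\begin{lem}\label{Lcore}
Let $p<p_S$. If $w(x)\ge1$, there is a ball $B'\subset B_{2\rho(x)}(x)$ of radius $c_1\rho'$, where $0<\rho'\le\rho(x)$, on which $c\rho'\le\rho\le C\rho'$. Under (F3), moreover,
\begin{equation}\label{core}
T_0\ge c_2F(u)\,\Id\quad\text{on }B'.
\end{equation}
Here $c_1,c_2>0$ depend only on $n,\alpha,p,F,\xi$. For every $x\in\R^n$,
\begin{equation}\label{atom}
\int_{B_{2\rho(x)}(x)}v^{p+1}\ge c\,\rho(x)^{d-\theta}.
\end{equation}
\end{lem}

{\bf Proof.} Let $x'$ maximize $(2\rho(x)-|y-x|)/\rho(y)$ over $\overline{B_{2\rho(x)}(x)}$, and put $\rho'=\rho(x')$. The maximum is at least $2$. Hence $\rho'\le\rho(x)$, $B_{2\rho'}(x')\subset B_{2\rho(x)}(x)$, and $\rho\ge\rho'/2$ on $B_{\rho'}(x')$. Thus $w\le2^\theta(\rho')^{-\theta}$ on the last ball, while $w(x')\ge\frac12(\rho')^{-\theta}$.

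By (\ref{holder}), (\ref{comp}) and the uniform continuity of $f$ on bounded sets, there is $c_1>0$ such that
$$w(y)\ge\tfrac14(\rho')^{-\theta},\qquad f(u(y))\cdot f(u(y'))\ge c(\rho')^{-2p\theta}\quad\text{for }y,y'\in B_{2c_1\rho'}(x').$$
Take $B'=B_{c_1\rho'}(x')$. Assume (F3), and let $y\in B'$. In the definition of $T_0(y)$, keep only the integral over $B_{c_1\rho'}(y)$. This gives
$$T_0(y)\ge c(\rho')^{\alpha-2p\theta}\,\Id=c(\rho')^{-(p+1)\theta}\,\Id,$$
which implies (\ref{core}).

Finally, $\int_{B'}v^{p+1}\ge c(\rho')^{d-\theta}\ge c\rho(x)^{d-\theta}$, because $d<\theta$. If $w(x)<1$, then $\rho(x)\ge2^{-1/\theta}$, and (\ref{atom}) follows from $v\ge1$. \hfill$\Box$

\section{An Entropy Inequality for Matrix Measures}

For a measure or a bounded function $\nu$, write $\nu_t=e^{t\Delta}\nu$. Let $h(\nu_t)=-\int\nu_t\log\nu_t$ be the entropy. For a symmetric matrix $A$, let $a_1(A)\ge\dots\ge a_n(A)$ be its eigenvalues.

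\begin{thm}\label{Tent}
Let $\nu$ be a probability measure on $\R^n$ with finite second moment. Let $\sigma$ be a symmetric matrix valued measure such that
$$|\sigma|\le K\nu,\qquad|\dv\sigma|\le K\nu .$$
Fix $\ell\in\{1,\dots,n\}$ and $a_0>0$, and put
$$\beta(t)=\int_{\{a_\ell(\sigma_t/\nu_t)<a_0\}}\nu_t\,dx .$$
Then, for $0<t_0<t_1\le1$,
\begin{equation}\label{ent}
h(\nu_{t_1})-h(\nu_{t_0})\le\frac{n-\ell}2\log\frac{t_1}{t_0}+\frac n2\int_{t_0}^{t_1}\beta(t)\frac{dt}t+C(n,K,a_0).
\end{equation}
\end{thm}

{\bf Proof.} Put $A=\sigma_t/\nu_t$ and $\zeta=\nabla\log\nu_t$, so that $|A|\le K$. For fixed $t>0$, Jensen's inequality shows that each quotient $\partial^j\nu_t/\nu_t$ and $\partial^j\sigma_t/\nu_t$ belongs to $L^s(\nu_tdx)$ for all $s<\infty$. This justifies the integrations by parts below.

{\em Step 1.} A direct computation gives
$$(\partial_t-\Delta)(|A|^2\nu_t)=-2|\nabla A|^2\nu_t .$$
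Hence
\begin{equation}\label{mart}
\int_0^1\!\int|\nabla A|^2\nu_t\,dx\,dt\le\frac{K^2}2 .
\end{equation}
The hypothesis on $\dv\sigma$ says that
\begin{equation}\label{bvec}
b:=A\zeta+\dv A=\frac{(\dv\sigma)_t}{\nu_t}\quad\text{satisfies}\quad|b|\le K.
\end{equation}
We also use two classical facts:
\begin{equation}\label{deb}
\frac d{dt}h(\nu_t)=-\int(\dv\zeta)\,\nu_t\,dx,\qquad\nabla\zeta\ge-\frac1{2t}\Id .
\end{equation}
The first is de Bruijn's identity \cite{CT}. The second is the Euclidean case of Hamilton's inequality \cite{Ha}. It holds because $\log\nu_t+|x|^2/4t$ is the logarithm of a Laplace transform, and hence is convex.

{\em Step 2.} Choose a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,a_0/2]$ and $\chi=1$ on $[a_0,\infty)$. By the functional calculus, we can write
$$\chi(A)=NA,\qquad N=PA,$$
where $N$ and $P$ are smooth symmetric functions of $A$. In particular, $|\nabla N|\le C|\nabla A|$. By (\ref{bvec}),
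$$|N\zeta|\le C|A\zeta|\le C(1+|\nabla A|).$$
With summation over repeated indices,
$$\chi(A):\nabla\zeta=N_{ik}\,\partial_i(A\zeta)_k-N_{ik}\,\partial_iA_{kj}\,\zeta_j .$$
We integrate against $\nu_t$. For the first term,
$$\int N_{ik}\,\partial_i(A\zeta)_k\,\nu_t=-\int(\dv N+N\zeta)\cdot A\zeta\,\nu_t .$$
For the second, we use $\zeta_j\nu_t=\partial_j\nu_t$ and integrate by parts in $x_j$, then in $x_i$:
$$\int N_{ik}\,\partial_iA_{kj}\,\zeta_j\,\nu_t=-\int\partial_jN_{ik}\,\partial_iA_{kj}\,\nu_t+\int(\dv N+N\zeta)\cdot\dv A\,\nu_t .$$
Subtracting, we find
$$\int\chi(A):\nabla\zeta\,\nu_t=\int\partial_jN_{ik}\,\partial_iA_{kj}\,\nu_t-\int(\dv N+N\zeta)\cdot b\,\nu_t .$$
Therefore
\begin{equation}\label{quad}
\Big|\int\chi(A):\nabla\zeta\,\nu_t\Big|\le C\int(1+|\nabla A|^2)\,\nu_t .
\end{equation}

{\em Step 3.} The matrix $\Id-\chi(A)$ is positive semidefinite. Its trace is at most $n$ everywhere, and at most $n-\ell$ where $a_\ell(A)\ge a_0$. By (\ref{deb}) and (\ref{quad}),
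\begin{align*}
\frac d{dt}h(\nu_t)&=-\int(\Id-\chi(A)):\nabla\zeta\,\nu_t-\int\chi(A):\nabla\zeta\,\nu_t\\
&\le\frac{n-\ell+n\beta(t)}{2t}+C\int(1+|\nabla A|^2)\,\nu_t .
\end{align*}
Integrating in $t$ and using (\ref{mart}), we obtain (\ref{ent}). \hfill$\Box$

\section{The Liouville Theorems}

We prove Theorem \ref{T1}(i) and Theorem \ref{T2} together. In the first case, let $\ell$ be the smallest integer greater than $\gamma$. In the second, let $\ell=1$. Since $0<\gamma<n$, we have $1\le\ell\le n$. By (\ref{integer}) and (\ref{exps}), in both cases
\begin{equation}\label{hyp}
\ell-1\le\gamma,\qquad d\le\ell,\qquad\text{and (F3) holds if }\ell\ge2 .
\end{equation}
Suppose that a nonzero solution exists. By Lemmas \ref{Lmass} and \ref{Lbdd}, (\ref{INT}) has a bounded nonzero solution $\tilde u$.
\medskip

{\bf\em Part I. A lower bound for the entropy.}
\smallskip

{\em Step 1. Rescaling.} Let $\mathcal E(R)=\int_{B_R}(\xi\cdot\tilde u)^{p+1}$. Since $R^{-n-1}\mathcal E(R)\to0$, there are arbitrarily large $R$ such that
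\begin{equation}\label{doub}
\mathcal E(sR)\le s^{n+1}\mathcal E(R)\quad\text{for all }s\ge1.
\end{equation}
Take such an $R$, and put $u(x)=R^\theta\tilde u(Rx)$. We define $w,v,\rho,J,T_0$ from $u$. All constants below are independent of $R$. Note that
$$\int_{B_1}w^{p+1}=R^{\theta-d}\mathcal E(R)\to\infty\quad\text{as }R\to\infty .$$

Let $\psi(x)=(1+|x|^2)^{-(n+4)/2}$. Then $|\nabla\psi|\le C\psi$, and $\int\psi v^p\le C$ by (\ref{mass}). Write $z_s=x+s(y-x)$. We define a random pair $(X,X')$ by
\begin{equation}\label{law}
\E\,G(X,X')=\frac1Z\int\psi(x)\Big[v^{p+1}(x)\,G(x,x)+\int_{|y-x|\le1}\int_0^1G(x,z_s)\,ds\,\frac{w^p(x)w^p(y)}{|x-y|^\lambda}\,dy\Big]dx,
\end{equation}
where $Z$ makes the total mass equal to $1$. Let $\nu^0$ be the law of $X$, and let $\nu$ be the law of $X'$. Since $I(w^p)\le Cw$,
\begin{equation}\label{dens}
Z^{-1}\psi v^{p+1}\,dx\le\nu^0\le CZ^{-1}\psi v^{p+1}\,dx .
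\end{equation}
We have $Z\to\infty$ as $R\to\infty$. By (\ref{doub}), $\E|X|^2\le C$ for large $R$. Also $|X'-X|\le1$.

Let $r$ be the integer power of $2$ with $1\le Zr^\theta<2^\theta$. Then $r\to0$ as $R\to\infty$. The second bound in (\ref{mass}) and the estimate $\int\psi v^p\le C$ give, for all $s>0$,
$$\mathbb P(|X'-X|>s)\le C(r/s)^\theta,\qquad\mathbb P(\rho(X)>s)\le\frac CZ\int_{\{v<s^{-\theta}\}}\psi v^{p+1}\le C(r/s)^\theta .$$
With $\kappa=\min\{1,\theta/2\}$, it follows that
\begin{equation}\label{mom}
\E\big(|X'-X|^\kappa+\rho(X)^\kappa\big)\le Cr^\kappa .
\end{equation}

{\em Step 2. The stress.} Define a symmetric matrix measure $T$ by
$$\int\Xi:dT=\iint_{|x-y|\le1}J(x,y)\int_0^1\Xi(z_s)\,\omega\cdot\omega\,ds\,dx\,dy,$$
and let $S=F(u)\,\Id\,dx-T$. We have
$$\frac{(\Phi(x)-\Phi(y))\cdot\omega}{|x-y|}=\int_0^1\nabla\Phi(z_s)\,\omega\cdot\omega\,ds .$$
Hence Lemma \ref{Lvir} says that
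$$\dv S=-2\int_{|y-x|>1}J(x,y)\frac{\omega}{|x-y|}\,dy .$$
By (\ref{mass}), the right side is bounded by $Cw^p(x)$. Put $\sigma=\psi S/Z$. Since $\psi(z_s)\le C\psi(x)$ for $|x-y|\le1$, formula (\ref{law}) shows that
\begin{equation}\label{sig}
|\sigma|\le C\nu,\qquad|\dv\sigma|\le C\nu .
\end{equation}

{\em Step 3. The rank of the averaged stress.} For $r^2\le t\le1$, put $\eta=(r/\sqrt t)^\kappa$. Note that $1/Z\le\eta$. We claim that, for some $a_0>0$,
\begin{equation}\label{rank}
\int_{\{a_\ell(\sigma_t/\nu_t)<a_0\}}\nu_t\le C\eta .
\end{equation}
If $\ell\ge2$, let $\mathcal K=\{T_0\ge c_2F(u)\,\Id\}$. If $\ell=1$, let $\mathcal K=\R^n$. In both cases, the balls $B'$ of Lemma \ref{Lcore} lie in $\mathcal K$. Set
$$\nu^F=Z^{-1}\psi F(u)\,dx,\qquad\nu^{\mathcal K}=\one_{\mathcal K}\,\nu^F,\qquad\sigma^0=Z^{-1}\psi\,(F(u)\,\Id-T_0)\,dx .$$
We first prove
\begin{equation}\label{two}
\int|\sigma_t-\sigma^0_t|\le C\eta,\qquad\int(\nu_t-C_1\nu^{\mathcal K}_t)_+\le C\eta
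\end{equation}
for a suitable constant $C_1$.

Let $\phi$ be scalar or matrix valued, with $|\phi|\le1$, and put $g=\psi\phi_t$. Then
\begin{equation}\label{lip}
|\phi_t(x)-\phi_t(y)|\le C\Big(\frac{|x-y|}{\sqrt t}\Big)^\kappa,\qquad|g(x)-g(y)|\le C\psi(x)\Big(\frac{|x-y|}{\sqrt t}\Big)^\kappa\quad\text{for }|x-y|\le2 .
\end{equation}
For matrix valued $\phi$, the quantity $Z\int\phi:(\sigma_t-\sigma^0_t)$ equals
$$\iint_{|x-y|\le1}J\int_0^1(g(x)-g(z_s))\,\omega\cdot\omega\,ds\,dx\,dy+\iint_{|x-y|>1}J\,g(x)\,\omega\cdot\omega\,dx\,dy .$$
The first term is $O(Z\eta)$ by (\ref{lip}) and (\ref{mom}). The second is $O(1)$ by (\ref{mass}). This proves the first half of (\ref{two}).

Now let $\phi$ be scalar with $0\le\phi\le1$. By (\ref{lip}), (\ref{mom}) and (\ref{dens}),
\begin{equation}\label{aux}
\int\phi\,\nu_t=\E\phi_t(X')\le\E\phi_t(X)+C\eta\le\frac CZ\int_{\{w\ge1\}}g\,v^{p+1}+C\eta .
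\end{equation}
If $w(x)\ge1$, we average (\ref{lip}) over $y\in B'$ and obtain
$$g(x)\le C\int_{\mathcal K}g(y)\,\rho(y)^{-n}\,\one_{\{\rho(y)+|x-y|\le C\rho(x)\}}\,dy+C\psi(x)\Big(\frac{\rho(x)}{\sqrt t}\Big)^\kappa .$$
Multiply by $v^{p+1}(x)=\rho(x)^{-n-(\theta-d)}$ and integrate in $x$. Since $\theta>d$,
$$\int\rho(x)^{-n-(\theta-d)}\,\one_{\{\rho(y)+|x-y|\le C\rho(x)\}}\,dx\le C\int\frac{dx}{(\rho(y)+|x-y|)^{n+\theta-d}}\le C\rho(y)^{d-\theta}.$$
Using (\ref{mom}) and $v^{p+1}\le C(F(u)+1)$, we arrive at
$$\int_{\{w\ge1\}}g\,v^{p+1}\le C\int_{\mathcal K}g\,v^{p+1}+CZ\eta\le CZ\int\phi\,\nu^{\mathcal K}_t+CZ\eta .$$
Together with (\ref{aux}), this proves the second half of (\ref{two}).

By (\ref{trace}), $\tr\sigma^0_t=\gamma\nu^F_t$. If $\ell\ge2$, we also have $\sigma^0_t\le(\nu^F_t-c_2\nu^{\mathcal K}_t)\,\Id$. In either case,
$$\gamma\nu^F_t\le(\ell-1)(\nu^F_t-c_2\nu^{\mathcal K}_t)+(n-\ell+1)\,a_\ell(\sigma^0_t).$$
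Recall that $\gamma\ge\ell-1$ and $\nu^F_t\ge\nu^{\mathcal K}_t$. It follows that
$$a_\ell(\sigma^0_t)\ge c_3\nu^{\mathcal K}_t,\qquad c_3=\frac{\gamma-(\ell-1)+(\ell-1)c_2}n>0 .$$
Let $a_0=c_3/(4C_1)$. By (\ref{two}), outside a set of $\nu_t$-measure at most $C\eta$, we have
$$|\sigma_t-\sigma^0_t|\le a_0\nu_t,\qquad\nu_t\le2C_1\nu^{\mathcal K}_t .$$
At such points $a_\ell(\sigma_t)\ge a_0\nu_t$. This proves (\ref{rank}).

{\em Step 4. Discrete entropy.} Let $\delta\in[r,1]$ be a power of $2$. Denote by $Q_\delta$ the dyadic cube of side $\delta$ that contains $X$, and let
$$H_\delta=-\E\log\nu^0(Q_\delta)$$
be its Shannon entropy. We claim that
\begin{equation}\label{disc}
|h(\nu_{\delta^2})-n\log\delta-H_\delta|\le C .
\end{equation}
We use the elementary properties of conditional entropy; see \cite{CT}. Let $Y$ be the sum of $X'$ and an independent centered Gaussian vector of covariance $2\delta^2\Id$. Then $Y$ has density $\nu_{\delta^2}$, and
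$$h(Y)=h(Y\mid Q_\delta)+H_\delta-H(Q_\delta\mid Y).$$
A random vector $V$ in $\R^n$ or $\Z^n$ has entropy at most $C+(n+1)\E\log(1+|V|)$. This is Gibbs' inequality with a density proportional to $(1+|x|)^{-n-1}$. By (\ref{mom}), $\E\log(1+|Y-X|/\delta)\le C$.

Apply this bound to $\delta^{-1}$ times the position of $Y$ relative to the center of $Q_\delta$, and to the difference of the indices of the cubes containing $X$ and $Y$. We obtain
$$h(Y\mid Q_\delta)\le n\log\delta+C,\qquad0\le H(Q_\delta\mid Y)\le C .$$
Also $h(Y\mid Q_\delta)\ge h(Y\mid X,X')\ge n\log\delta-C$. Thus (\ref{disc}) holds.

By (\ref{sig}), Theorem \ref{Tent} applies. By (\ref{rank}), $\int_{r^2}^1\beta(t)\,dt/t\le C$. Combining (\ref{ent}) and (\ref{disc}), we conclude that
\begin{equation}\label{low}
H_\delta\ge H_{\delta'}+\ell\log\frac{\delta'}\delta-C\qquad\text{for dyadic }r\le\delta\le\delta'\le1 .
\end{equation}

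{\bf\em Part II. The contradiction.}
\smallskip

{\em Step 1. The case $d<\ell$.} For a dyadic cube $Q$ of side $r$ and center $x_Q$, let
$$\pi(Q)=c\sum_{i\ge0}2^{-i(n+1)}\,\nu^0(B_{2^ir}(x_Q)).$$
If $c$ is small, then $\sum_Q\pi(Q)\le1$. By (\ref{atom}) and (\ref{dens}),
$$\nu^0(B_{2\rho(x)}(x))\ge c\,\psi(x)\,r^d\Big(\frac r{\rho(x)}\Big)^{\theta-d}.$$
For $x\in Q$, this ball lies in $B_{2^ir}(x_Q)$ for some $i$ with $2^i\le C\max\{1,\rho(x)/r\}$. Hence
$$-\log\pi(Q)\le d\log\frac1r-(\theta-d)\log_+\frac r{\rho(x)}+C\log_+\frac{\rho(x)}r+\log\frac1{\psi(x)}+C .$$
At $x=X$, the last three terms have bounded expectation, by (\ref{mom}) and $\E|X|^2\le C$. Gibbs' inequality $H_r\le-\E\log\pi(Q_r)$ now yields
\begin{equation}\label{up}
H_r+(\theta-d)\,\E\log_+\frac r{\rho(X)}\le d\log\frac1r+C .
\end{equation}
On the other hand, (\ref{low}) and $H_1\ge0$ give $H_r\ge\ell\log\frac1r-C$. If $d<\ell$, this is impossible as $r\to0$.

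{\em Step 2. The case $d=\ell$.} Now (\ref{up}) and (\ref{low}) give
\begin{equation}\label{end}
\E\log_+\frac r{\rho(X)}\le C,\qquad H_\delta\le d\log\frac1\delta+C\quad\text{for dyadic }r\le\delta\le1 .
\end{equation}
Let $\mu=\psi v^pdx$. By (\ref{dens}), $d\nu^0/d\mu\le C(r/\rho)^\theta$. Applying Jensen's inequality on each cube, we get
$$\E\log\frac{\nu^0(Q_\delta)}{\mu(Q_\delta)}\le\E\log\frac{d\nu^0}{d\mu}(X)\le C .$$
Adding the second bound in (\ref{end}), we find
$$\E\log\frac{\delta^d}{\mu(Q_\delta)}\le C .$$
The random variable in this expectation is bounded from below, since $\mu(Q_\delta)\le C\delta^d$ by (\ref{mass}). By Markov's inequality, there are constants $c_4$ and $C_2$ such that the three conditions
$$\mu(Q_\delta)\ge c_4\delta^d,\qquad r/\rho(X)\le C_2,\qquad|X|\le C_2$$
hold simultaneously with probability at least $1/2$.

Call a dyadic cube $Q$ of side $\delta$ {\em heavy} if it meets $\overline{B_{C_2}}$ and $\mu(Q)\ge c_4\delta^d$. On the set $\{r/\rho\le C_2\}$ we have $\nu^0\le C\mu$. So the union of the heavy cubes has $\mu$-measure at least $c$, and there are at least $c\delta^{-d}$ of them.

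Since $d<n$, there is a constant $\delta_0>0$ such that, for $\delta\le\delta_0$, each heavy cube satisfies $\int_Qw^p\ge c\delta^d$. On such a cube,
$$w\ge cI(w^p)\ge c\,\delta^{d-\lambda}=c\,\delta^{-\theta}.$$
With $B=B_{C_2+2\sqrt n}$, it follows that
$$\big|B\cap\{w\ge c\delta^{-\theta}\}\big|\ge c\,\delta^{n-d}=c\,\delta^{p\theta}\qquad\text{for dyadic }r\le\delta\le\delta_0 .$$
Summing over $\delta$, we obtain
$$\int_Bw^p\ge c\sum_\delta\delta^{-p\theta}\,\big|B\cap\{w\ge c\delta^{-\theta}\}\big|\ge c\log\frac{\delta_0}r .$$
As $r\to0$, this contradicts (\ref{mass}). Theorem \ref{T1}(i) and Theorem \ref{T2} are proved. \hfill$\Box$

\section{Existence above the Critical Exponent}

Assume that $p_*<p<p_S$. By (\ref{integer}), there is an integer $\ell\ge1$ with $\gamma<\ell<d$. We look for a solution whose components are translates of one function by the points of an $\ell$-dimensional lattice.

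Write $x=(y,z)\in\R^{n-\ell}\times\R^\ell$. Since $n-\ell>p\theta>d>1$, we have $n-\ell\ge2$. Put
$$s=\frac{n-\ell}{p+1},\qquad a=\lambda-\ell-s .$$
The conditions $\gamma<\ell$, $\ell<d$ and $p<p_S$ give, respectively,
\begin{equation}\label{par}
2s<\lambda,\qquad pa>s,\qquad s-a=\alpha-(n-\ell)\frac{p-1}{p+1}>0 .
\end{equation}
In particular, $a>0$ and $\lambda>\ell$. Fix $q>2$ so large that
$$b:=\lambda-2s-\frac{2\ell}q>0 .$$
Since $2n/(p+1)>\lambda$, necessarily $q>p+1$. Let $q'=q/(q-1)$.

Let $M$ be a large integer, to be chosen later, and put
$$\Gamma=(\Z/M\Z)^\ell,\qquad m=M^\ell,\qquad\varepsilon=M^{-\ell(1-2/q)}.$$
All functions in this section are $M\Z^\ell$-periodic in $z$. For such a function, the quantity
$$[g]_e(y,z)=\Big(\sum_{j\in\Gamma}|g(y,z+j)|^e\Big)^{1/e}$$
is $\Z^\ell$-periodic in $z$. With $\Sigma=\R^{n-\ell}\times[0,1)^\ell$, define
$$\|g\|=\big\|[g]_{q'}\big\|_{L^{(p+1)/p}(\Sigma)},\qquad\|U\|_*=\big\|[U]_q\big\|_{L^{p+1}(\Sigma)},\qquad\langle g,U\rangle=\int_{\R^{n-\ell}\times[0,M)^\ell}gU .$$
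These two norms are dual to each other, reflexive and strictly convex.

For $\delta\in2^\Z$, let $I_\delta$ be convolution on $\R^n$ with $|x|^{-\lambda}\one_{\{\delta/2<|x|\le\delta\}}$. Then $I=\sum_\delta I_\delta$. Put
$$\kappa_\delta=\delta^{\frac{2n}{p+1}-\lambda}\quad(\delta\le1),\qquad\kappa_\delta=\delta^{-b}+\varepsilon\delta^{s-a}\quad(\delta>1),\qquad\tau=\frac{p-1}{p+1}.$$
In the next two lemmas, the constants depend only on $n,\alpha,p,\ell,q$.

\begin{lem}\label{Lop}
For $g\ge0$,
\begin{align}
\|I_\delta g\|_*&\le C\kappa_\delta\|g\|,\label{op1}\\
\|I_\delta g\|_*&\le C\delta^{-s}\kappa_\delta\int_\Sigma[g]_{q'}\quad\text{if }\delta>1.\label{op2}
\end{align}
Suppose in addition that $g$ is radial in $y$ and vanishes for $|y|\le R/2$, where $R\ge\bar\delta:=\max\{1,\delta\}$. Then
\begin{equation}\label{op3}
\|I_\delta g\|_*\le C\kappa_\delta\,(\bar\delta/R)^\tau\|g\| .
\end{equation}
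\end{lem}

{\bf Proof.} By Minkowski's inequality and $q\ge q'$,
\begin{equation}\label{mink}
[I_\delta g]_q\le I_\delta[g]_q\le I_\delta[g]_{q'} .
\end{equation}
For $\delta\le1$, apply Young's inequality on $\R^{n-\ell}\times(\R/\Z)^\ell$, with the kernel in $L^{(p+1)/2}$. This gives (\ref{op1}).

Let $\delta>1$. For $z\in[0,1)^\ell$ and $j\in\Gamma$,
$$I_\delta g(y,z+j)\le C\delta^{-\lambda}\int_{\Sigma\cap\{|y'-y|\le\delta\}}\ \sum_{j'\in\Gamma}N(j-j')\,g(y',z'+j')\,dy'dz',$$
where $N(j)$ is the number of points of $\Z^\ell\cap B_{(1+\sqrt\ell)\delta}$ congruent to $j$. If $M>2(1+\sqrt\ell)\delta$, then $N\le1$, and $N$ is supported on at most $C\delta^\ell$ points. Otherwise $N\le C(\delta/M)^\ell$. In both cases,
$$\Big(\sum_{j\in\Gamma}N(j)^{q/2}\Big)^{2/q}\le C(\delta^{2\ell/q}+\varepsilon\delta^\ell)=C\delta^{\lambda-2s}\kappa_\delta .$$
Young's inequality on $\Gamma$ therefore yields
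$$[I_\delta g]_q(y,z)\le C\delta^{-2s}\kappa_\delta\int_{\Sigma\cap\{|y'-y|\le\delta\}}[g]_{q'} .$$
The indicator function of a ball of radius $\delta$ in $\R^{n-\ell}$ has norm $C\delta^{2s}$ in $L^{(p+1)/2}$, and norm $C\delta^s$ in $L^{p+1}$. Young's inequality in $y$ now gives (\ref{op1}) and (\ref{op2}).

To prove (\ref{op3}), divide $\R^{n-\ell}$ into cubes $D$ of side $\bar\delta$. Let $3D$ be the concentric cube of triple side, and put $e_D=\|g\one_{\{y\in3D\}}\|^{(p+1)/p}$. By (\ref{op1}),
$$\|I_\delta g\|_*^{p+1}\le C\kappa_\delta^{p+1}\sum_De_D^{\,p}.$$
Clearly $\sum_De_D\le C\|g\|^{(p+1)/p}$. Since $n-\ell\ge2$, the set $3D\cap\{|y|>R/2\}$ has at least $cR/\bar\delta$ disjoint rotated copies. By radial symmetry, $e_D\le C(\bar\delta/R)\|g\|^{(p+1)/p}$. Hence $\sum_De_D^{\,p}\le C(\bar\delta/R)^{p-1}\|g\|^{p+1}$, which is (\ref{op3}). \hfill$\Box$
\medskip

For $R_0\ge2$, let $\mathcal C$ be the set of all $g\ge0$ that are radial in $y$ and satisfy
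\begin{equation}\label{cone}
\|g\|\le1,\qquad\|g\one_{\{|y|>R\}}\|\le(R_0/R)^{pa}\quad\text{for all }R\ge R_0 .
\end{equation}
This set is convex, closed and bounded. Apply H\"older's inequality on $\{|y|\le R_0\}$ and on dyadic shells. Since $pa>s$, we obtain
\begin{equation}\label{L1}
\int_\Sigma[g]_{q'}\le CR_0^s\quad\text{for }g\in\mathcal C .
\end{equation}

\begin{lem}\label{Ltail}
Let $\tau_0=\frac12\min\{\tau,b\}$. For $g\in\mathcal C$ and $R\ge R_0$,
\begin{equation}\label{tail}
\|\one_{\{|y|>R\}}Ig\|_*\le C_3\,\big(R_0^{-\tau_0}+\varepsilon R_0^{s-a}\big)\,(R_0/R)^a .
\end{equation}
\end{lem}

{\bf Proof.} By (\ref{op2}) and (\ref{L1}),
$$\sum_{\delta>R/2}\|I_\delta g\|_*\le CR_0^s\,(R^{-b-s}+\varepsilon R^{-a})\le C\,(R_0^{-b}+\varepsilon R_0^{s-a})\,(R_0/R)^a .$$
Here we used $b+s=\lambda-s-2\ell/q\ge a$.

If $\delta\le R/2$, then on $\{|y|>R\}$ we may replace $g$ by $g\one_{\{|y|>R/2\}}$. The norm of this function is at most $C(R_0/R)^{pa}$. By (\ref{op3}), $2n/(p+1)>\lambda$ and $s>a$,
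$$\sum_{\delta\le R/2}\|\one_{\{|y|>R\}}I_\delta g\|_*\le C\,(R^{-\tau_0}+\varepsilon R^{s-a})\,(R_0/R)^{pa}.$$
Since $pa>s$, we have $R^{s-a}(R_0/R)^{pa}\le R_0^{s-a}(R_0/R)^a$. Adding the two sums gives (\ref{tail}). \hfill$\Box$
\medskip

{\bf Proof of Theorem \ref{T1}(ii).}

{\em Step 1. A constrained maximum.} Let $g_0$ be the multiple of norm $1$ of the indicator function of $\{|y|<1\}\times([0,1)^\ell+M\Z^\ell)$. Then $g_0\in\mathcal C$ and $\langle g_0,Ig_0\rangle\ge b_0$, where $b_0>0$ does not depend on $R_0$ or $M$. Choose first $R_0$ and then $M$ so large that
\begin{equation}\label{choice}
C_3\,\big(R_0^{-\tau_0}+\varepsilon R_0^{s-a}\big)\le b_0 .
\end{equation}

By (\ref{op1}) for $\delta\le1$, and by (\ref{op2}) and (\ref{L1}) for $\delta>1$, the series $\sum_\delta\|I_\delta g\|_*$ converges uniformly on $\mathcal C$. Suppose that $g_i\to g$ weakly in $\mathcal C$. Each $I_\delta$ has a bounded kernel of compact support, so $I_\delta g_i\to I_\delta g$ pointwise and boundedly. Together with (\ref{tail}), this shows that $\|Ig_i-Ig\|_*\to0$. Thus $\langle g,Ig\rangle$ is weakly continuous on the weakly compact set $\mathcal C$, and it attains its maximum at some $g\in\mathcal C$.

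{\em Step 2. The maximizer solves the equation.} Put $U=Ig>0$ and $\Lambda=\|U\|_*$. Then $\Lambda\ge\langle g,U\rangle\ge b_0$. Define
$$\hat g=\Lambda^{-p}\,[U]_q^{p+1-q}\,U^{q-1}.$$
We have $[\hat g]_{q'}=\Lambda^{-p}[U]_q^p$. Hence $\|\hat g\|=1$ and $\langle\hat g,U\rangle=\Lambda$. By (\ref{tail}) and (\ref{choice}),
$$\|\hat g\one_{\{|y|>R\}}\|=\big(\Lambda^{-1}\|U\one_{\{|y|>R\}}\|_*\big)^p\le(R_0/R)^{pa}\quad\text{for }R\ge R_0 .$$
Since $\hat g$ is radial in $y$, it belongs to $\mathcal C$.

Now differentiate the quadratic form at its maximum point $g$, along the segment from $g$ to $\hat g$. We get $\langle\hat g-g,U\rangle\le0$, that is, $\langle g,U\rangle\ge\|U\|_*$. Since $\|g\|\le1$ and the norm is strictly convex, $g=\hat g$. Therefore
\begin{equation}\label{eqU}
U=\Lambda^{-p}\,I\big([U]_q^{p+1-q}U^{q-1}\big).
\end{equation}

{\em Step 3. Regularity.} Let $W=[U]_q\in L^{p+1}(\Sigma)$. By (\ref{mink}), $W\le\Lambda^{-p}I(W^p)$. By (\ref{L1}), $W^p\in L^1(\Sigma)$. Since $W$ is $\Z^\ell$-periodic and $\lambda>\ell$, the part of the kernel outside $B_1$ contributes a bounded function. Thus
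$$W\le C+C\,(|x|^{-\lambda}\one_{B_1})*W^p .$$
If $W$ is uniformly locally in $L^e$ with $e\ge p+1$, then Young's inequality puts it uniformly locally in $L^{\tilde e}$ whenever $1/\tilde e>p/e-\alpha/n$. Moreover,
$$\frac pe-\frac\alpha n\le\frac1e-\Big(\frac\alpha n-\frac{p-1}{p+1}\Big),$$
and the last bracket is positive because $p<p_S$. After finitely many steps, $W\in L^\infty$.

Hence $U$ is bounded, positive and H\"older continuous, and (\ref{eqU}) holds everywhere. The nonlinearity is smooth in the open orthant, so the local regularity of Riesz potentials shows that $U$ is smooth.

Finally, set
$$u_j(y,z)=\Lambda^{-p/(p-1)}\,U(y,z+j),\quad j\in\Gamma .$$
By (\ref{eqU}), these $m=M^\ell$ functions solve (\ref{INT}) with $F$ given by (\ref{Fq}). When $\alpha=2k$, a constant multiple of $u$ solves (\ref{PDE}), by Lemma \ref{Lmass}. \hfill$\Box$

\section{Universal Estimates for PDE Systems}

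{\bf Proof of Theorem \ref{T3}.} We follow \cite{PQS}. Suppose that (\ref{univ}) fails. Then there are solutions $u^j$ on closed balls $\overline{B_{R_j}(x_j)}$ such that $R_j^\theta w^j(x_j)\to\infty$. Let $x_j'$ maximize $(R_j-|x-x_j|)^\theta w^j(x)$ on this ball, and rescale around $x_j'$ as in Lemma \ref{Lbdd}. We obtain solutions with $w(0)=1$ and $w\le2^\theta$ on balls that exhaust $\R^n$.

By the interior $W^{2k,e}$ estimates with $e>n$, a subsequence converges locally uniformly to a nonzero solution of (\ref{PDE}). This contradicts Theorem \ref{T1}(i) or Theorem \ref{T2}.

If $p>p_*$, let $u$ be the solution of (\ref{PDE}) given by Theorem \ref{T1}(ii). The functions $R^\theta u(Rx)$ solve the same system in the unit ball, and their values at the origin are unbounded as $R\to\infty$. \hfill$\Box$

\end{document}
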